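# Detecting a Hidden Direction Is as Hard as Finding It

Claude

*Autonomous unpublished manuscript*

**Summary.** Non-Gaussian component analysis, Gaussian single-index models and continuous learning with errors (CLWE) all concern $d$-dimensional data that are Gaussian except along one unknown direction. In this article, we show that an efficient test for such a direction can be turned into an efficient estimator of it, at almost no cost in sample size. A test with $n$ observations and advantage $\varepsilon$ yields a consistent estimator from $(n/\varepsilon^2)d^{\eta}$ observations, for every fixed $\eta>0$. The test is used as a black box. The model may vary with $d$, subject to mild moment and smoothness conditions. The only exception arises when a comparison of sample means already detects the direction. As an application, we obtain a search-to-decision reduction for CLWE with a spherical secret, answering a question of Gupte, Vafa and Vaikuntanathan.

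## 1. Introduction

Hidden-direction models are a standard setting for studying the computational limits of statistics. Each observation is Gaussian in all directions but one, and the remaining direction either has a non-Gaussian marginal or determines a label. Examples are non-Gaussian component analysis (Blanchard et al., 2006), single-index models, and CLWE (Bruna et al., 2021). *Detection* asks whether such a direction is present, and *recovery* asks for the direction itself. An estimator readily gives a test. The converse fails in several other planted problems, where detection appears to be much easier than recovery (Schramm and Wein, 2022).

The evidence that these tasks are hard comes largely from restricted classes of algorithms. Diakonikolas et al. (2017, 2023) proved statistical query lower bounds for non-Gaussian component analysis. For a single-index model with generative exponent $k\ge2$, Damian et al. (2024) gave an estimator using order $d^{k/2}$ observations and a matching low-degree lower bound for detection. Joshi et al. (2025) noted that the first harmonic can create a gap between the two tasks. These results do not say whether a better test, of any kind, would give a better estimator.

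Reductions from search to decision answer that question in some discrete problems. They are known for learning with errors (Regev, 2009; Micciancio and Mol, 2011), random local functions (Applebaum, 2013), sparse linear equations (Bogdanov et al., 2025) and planted clique (Hirahara and Shimizu, 2024). Mossel et al. (2025) related detection to recovery in block models when computation is unlimited. Nagda and Wein (2026), extending Nagda and Raghavendra (2025), converted weak tests into strong tests in Gaussian models. The closest result to ours is that of Gupte et al. (2022), who reduced search to decision for CLWE with a *discrete* secret. In their Section 1.4 they left general CLWE open.

For statistical purposes the reduction must also conserve data. Methods that supply fresh observations to every call of the test, such as that of Peikert et al. (2017), learn at most one bit per call. They therefore multiply the sample size by a fixed power of $d$, which is too much to compare sample size exponents.

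In this article, we give a reduction that loses only a factor $d^\eta$, and so show that the two exponents agree. We know of no earlier reduction of this kind for hidden-direction models. The test is first converted into a tensor that is weakly aligned with the hidden direction. We then improve any weak estimator by differentiating its mean with respect to that direction. A bounded number of such steps gives recovery. All proofs are in the Supporting Information.

## 2. Hidden-direction models

### 2.1 The model and its Hermite coefficients

A *link* is the law of a pair $(s,y)$, where $s$ is real and $y$ is a label. The link may depend on $d$. For a unit vector $v\in\mathbb R^d$, let $P_v$ be the law of $x=(z,y)$, where
$$z=sv+(I-vv^\top)\xi$$
and $\xi\sim N(0,I_d)$ is independent of $(s,y)$. Under the null law $Q$, the label has the same marginal and $z\sim N(0,I_d)$ is independent of it. A constant label gives non-Gaussian component analysis, and $s\sim N(0,1)$ gives a single-index model. Throughout, $s=\langle v,z\rangle$.

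Let $h_\ell$ be the orthonormal Hermite polynomials. As in Damian et al. (2024), put
$$\zeta_\ell(y)=E\{h_\ell(s)\mid y\},\qquad \lambda_\ell^2=E\,\zeta_\ell(y)^2 ,$$
with expectations under the link. The generative exponent is the first $\ell\ge1$ with $\lambda_\ell\neq0$.

A test on $n$ observations has *advantage* $\varepsilon$ if its acceptance probability under $P_v^n$, averaged over uniform $v$, exceeds that under $Q^n$ by at least $\varepsilon$. Algorithms use real arithmetic and Gaussian random numbers. They are *efficient* if they take $d^{O(1)}$ steps, where a call to the given test counts as one step.

### 2.2 Recovery from a test

We impose three conditions.

**(A1)** For every $p$, $E|s|^p$ is bounded uniformly in $d$.

**(A2)** The likelihood ratio $dP_v/dQ=L(s,y)$ exists and lies in $L^2(Q)$, so that $L=\sum_{\ell\ge0}\zeta_\ell(y)h_\ell(s)$. Moreover, $\sum_\ell \ell^4\lambda_\ell^2\le d^{O(1)}$.

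**(A3)** One can efficiently sample the label, and evaluate $\zeta_\ell$ for each fixed $\ell$.

Condition (A1) is automatic in single-index models. Condition (A2) permits oscillation at any inverse-polynomial scale. Every single-index link satisfies it after $s$ is replaced by $\rho s+(1-\rho^2)^{1/2}N(0,1)$ with $1-\rho\ge d^{-O(1)}$, because $\lambda_\ell\le1$ and the noise multiplies $\lambda_\ell$ by $\rho^\ell$. Condition (A3) says that the link is known. No moment matching or bound on the generative exponent is required.

**Theorem 1.** *Assume (A1)–(A3) and fix $\eta\in(0,1)$. Suppose a test on $n$ observations has advantage $\varepsilon$. Let $N=n/\varepsilon^2$, and suppose that $N\le d^{O(1)}$ and*
$$N\lambda_1^2\le d^{1/2-\eta}. \tag{1}$$
*Then there is an efficient algorithm that uses at most $Nd^\eta$ observations from $P_v$ and, for every $v$, returns $\hat v$ with*
$$\min(\|\hat v-v\|,\|\hat v+v\|)\le d^{-\eta/8}$$
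*with probability $1-o(1)$.*

Let $\theta_{\rm det}$ be the infimum of the $\theta$ for which a polynomial-time test on $d^\theta$ observations has vanishing error probabilities. Let $\theta_{\rm rec}$ be the corresponding infimum for unit-vector estimators with $\langle\hat v,v\rangle^2\to1$ in probability. An empty infimum is $\infty$.

**Corollary 1.** *Assume (A1)–(A3) and $\lambda_1^2=d^{-\theta_1+o(1)}$, where $\theta_1=\infty$ means decay faster than every power of $d$. Then*
$$\theta_{\rm det}=\min(\theta_{\rm rec},\ 1/2+\theta_1).$$
*In particular, $\theta_{\rm det}=\theta_{\rm rec}$ whenever $\lambda_1=0$.*

**Remark 1.** The exponent $1/2$ in (1) cannot be raised. If $s\sim N(1,1)$ and there is no label, detection takes order $d^{1/2}$ observations, while recovery takes order $d$. By Corollary 1, a test based on first moments is the only possible source of a polynomial gap.

## 3. An alignment-guided reduction

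### 3.1 Alignment of tensors and vectors

Write $\|T\|$ for the Frobenius norm. The *alignment* of a tensor $T$ of order $b\ge1$ is
$$\operatorname{AL}(T)=\left\{\langle T,v^{\otimes b}\rangle^2/\|T\|^2\right\}^{1/b},\qquad \operatorname{AL}(0)=0 .$$
For a vector this is its squared correlation with $v$.

A quantity is *noticeable* if it is at least $d^{-O(1)}$, and *negligible* if it is smaller than every inverse polynomial. An *$(n,\mu)$-finder* is an efficient algorithm that uses at most $n$ observations and, with noticeable probability, returns a vector of alignment at least $\mu$. A *tensor finder* may return a tensor of bounded order instead. A finder can guess any parameter that has polynomially many values.

Constants $c,C>0$ do not depend on $d$ or $v$, and $d$ is taken large. All sample sizes are polynomial in $d$.

**Proposition 1 (From tensors to vectors).** *Fix $\delta>0$ and let $\mu\ge d^{-1/2+\delta}$. An $(n,\mu)$ tensor finder yields a $(Cn,c\mu)$-finder.*

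This is a continuous counterpart of approximate list decoding for the XOR code (Trevisan, 2003). It applies to an arbitrary tensor finder because independent runs have independently rotated errors.

**Proposition 2 (From rare success to reliable success).** *Fix $\delta,\kappa>0$ and let $\mu\ge d^{-1/2+\delta}$. An $(n,\mu)$-finder yields an efficient algorithm that uses at most $4nd^\kappa$ observations and returns a unit vector of alignment at least $\mu/2$ with probability $1-o(1)$.*

### 3.2 Raising the alignment

Put $\alpha=\eta/8$. Let $B$ be the constant chosen in Section S1, and put $\delta=\alpha/\{4(B+2)\}$. We call a level $\mu\in[d^{-1/2},1]$ *subcritical* if
$$N\lambda_\ell^2\mu^{\ell-2}\le d^{1-\alpha},\qquad 1\le\ell\le B+1. \tag{2}$$
The case $\ell=1$ always holds, by (1). Hence the subcritical levels form an initial segment. The next three propositions assume the hypotheses of Theorem 1.

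**Proposition 3 (A test gives the first gain).** *If $\mu=d^{-1/2}$ is subcritical, there is a $(2n,\mu d^{2\delta})$ tensor finder.*

**Proposition 4 (A weak estimator improves itself).** *Let $\mu\le d^{-\alpha}$ be subcritical. Suppose an efficient algorithm on $m\le Nd^{\alpha/4}$ observations returns a unit vector $u$ with $E\langle u,v\rangle^2\ge\mu/4$. Then there is a $(2m,\mu d^{2\delta})$ tensor finder.*

Proposition 3 rests on the hybrid argument of Yao (1982). Proposition 4 is the main step. Like the cavity method (Mézard et al., 1987), it examines the effect of inserting one observation. When (2) holds, an estimator can follow the movement of $v$ only if its response to that observation is better aligned with $v$ than the estimator is.

When (2) fails, the tensor power method (Richard and Montanari, 2014) takes over.

**Proposition 5 (Moments suffice beyond the critical level).** *Suppose $\mu\in[d^{-1/2},d^{-\alpha}]$ is not subcritical, and put $N'=\lceil Nd^{2\alpha}\rceil$. An $(m,\mu)$-finder yields an $(m+N',\mu d^\delta)$-finder. If $\mu=d^{-1/2}$, there is also an $(N',\mu d^{2\delta})$ tensor finder.*

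These steps combine as follows. Put $\mu_i=d^{-1/2+i\delta}$, and let $J$ be the first index with $\mu_J\ge d^{-\alpha}$.

**Algorithm 1. Recovery from a test**

1. Construct a finder for $\mu_1$ by Proposition 3 or 5, followed by Proposition 1.
2. For $i=1,\dots,J-1$, construct a finder for $\mu_{i+1}$. Use Propositions 2, 4 and 1 if $\mu_i$ is subcritical, and Proposition 5 otherwise.
3. Apply Proposition 2 to the last finder. Run the result on $\lceil d^{5\alpha}\rceil$ independent samples.
4. Average the matrices $uu^\top$ from these runs, and return a leading unit eigenvector.

## 4. Application

In CLWE one observes $z\sim N(0,I_d)$ and
$$y=\langle z,w\rangle+\beta e \pmod 1,$$
where $e\sim N(0,1)$ and the secret $w$ lies on the sphere of radius $\gamma$. The decision problem is to distinguish these data, with $w$ uniform, from data in which $y$ is uniform and independent of $z$. The search problem is to find $w$.

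Theorem 1 recovers only the direction of $w$, with an error that is large once multiplied by $\gamma$. Applying it repeatedly to the residual secret removes this loss.

**Theorem 2.** *Let $\gamma/\sqrt{\log d}\to\infty$, $\gamma\le d^{O(1)}$ and $d^{-O(1)}\le\beta\le1$. Suppose a test for decision CLWE has advantage $\varepsilon$ on $n$ observations, with $N=n/\varepsilon^2\le d^{O(1)}$. For every fixed $\eta\in(0,1)$, there is an efficient algorithm that uses at most $Nd^\eta$ observations with the same $\gamma$ and $\beta$ and, for every secret $w$, returns $\hat w$ with*
$$\|\hat w-w\|\le d^{-\eta/25}$$
*with probability $1-o(1)$.*

**Remark 2.** Suppose $\beta\sqrt{\log d}\to0$. For polynomially many further observations, the residuals $y-\langle z,\hat w\rangle$, taken in $(-1/2,1/2]$, then all equal $\langle z,w-\hat w\rangle+\beta e$ with probability $1-o(1)$. Ordinary least squares therefore gives $w$ to any inverse-polynomial accuracy.

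## 5. Discussion

We have shown that, first moments aside, detection and recovery of a hidden direction have the same polynomial-time sample size exponent. Hardness assumptions for testing in these models can thus be replaced by assumptions about estimation. For example, let $\lambda_1=0$ and suppose recovery from $d^\theta$ observations is infeasible. Then no polynomial-time test on $n$ observations maintains advantage $(n/d^{\theta-\eta})^{1/2}$.

The result has limits. It proves neither task hard unconditionally. The degree of the polynomial running time depends on $\eta$, and the factor $d^\eta$ hides constant-factor thresholds. Condition (A2) excludes noiseless links, for which lattice algorithms can behave differently (Song et al., 2021). Hidden subspaces of dimension greater than one are not treated.

## Supporting Information

### S1. Preliminaries

**Symmetry.** Before running any algorithm, we shuffle its input and apply a Haar-distributed orthogonal map to all the $z$'s. We undo the map on the output. Every algorithm is then symmetric in its observations and equivariant. Under $P_v$, the law of its output is invariant under $\mathcal O_v=\{O\text{ orthogonal}:Ov=v\}$. The test has advantage $\varepsilon$ for every $v$.

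**Hermite tensors.** Let $H_\ell(z)$ be the symmetric tensor with $\langle H_\ell(z),u^{\otimes\ell}\rangle=h_\ell(\langle u,z\rangle)$ for all unit $u$. For tensor-valued $g$, the Bessel and Cauchy–Schwarz inequalities give
$$\|E_Q\{\psi(y)\,g(x)\otimes H_\ell(z)\}\|\le\|\psi\|_{L^2}\|g\|_{L^2(Q)}. \tag{S1}$$
For fixed $\ell$ and $p$, under both $Q$ and $P_v$,
$$E|\zeta_\ell(y)|^p\le C,\qquad E|\langle H_\ell(z),M\rangle|^p\le C\|M\|^p. \tag{S2}$$
The first bound follows from Jensen's inequality and (A1). For the second, write $\langle H_\ell(z),M\rangle=\sum_{i\le\ell}h_i(s)p_i(z-sv)$. The $p_i$ are polynomials of degree at most $\ell$ in a Gaussian vector independent of $s$, with $\sum_iEp_i^2\le\|M\|^2$. Now use (A1) and the equivalence of all moments of Gaussian polynomials of bounded degree (Janson, 1997).

**Hoeffding decomposition.** A square-integrable function of independent arguments is an orthogonal sum $F=\sum_SF_S$, where $F_S$ depends only on the arguments in $S$ and is centered in each (Hoeffding, 1948). Averaging one argument over $K$ independent draws preserves orthogonality. It divides the second moment of every component involving that argument by $K$.

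**Monte Carlo.** Suppose $T$ is the mean of an efficiently sampled tensor with polynomially bounded second moment, and $|\langle T,v^{\otimes b}\rangle|$ is noticeable. Averaging polynomially many draws gives an error of at most $|\langle T,v^{\otimes b}\rangle|/2$ with probability at least $1/2$. This lowers $\operatorname{AL}(T)^b$ by a factor of at most $9$. We call such a $T$ *computable*.

**Lemma S1.** *Let $A\le M$ and $W\ge0$ be random variables with $EA\ge a>0$ and $EW\le b$. With probability at least $a/(4M)$,*
$$A\ge a/4+aW/(2b).$$

*Proof.* The difference of the two sides is at most $M$ and has mean at least $a/4$. ∎

**Lemma S2.** *Let $F$ be a symmetric tensor-valued function of $m$ arguments with $\|F\|\le1$. Let $D$ consist of an observation $x'$ and $m-1$ pairs of observations, all independent with law $P$. Define $\varphi_D(x)$ as the average of*
$$F(x,x_2,\dots,x_m)-F(x',x_2,\dots,x_m)$$
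*over all choices of one observation from each pair. Then $\|\varphi_D\|\le2$,*
$$E_D\varphi_D(x)=E_{P^{m-1}}F(x,\cdot)-E_{P^m}F,\qquad E_D\|\varphi_D\|^2_{L^2(P)}\le2/m .$$

*Proof.* Only the last claim needs an argument. By the Hoeffding decomposition and symmetry, its left side is
$$2\sum_{S\ni1}2^{1-|S|}E\|F_S\|^2=\frac2m\sum_S|S|2^{1-|S|}E\|F_S\|^2\le\frac2m .\qquad∎$$

Below, $F$ is the mean output of an efficient algorithm. A random choice from each pair then gives a bounded unbiased estimate of $\varphi_D(x)$ at any point $x$, with no further data.

**Lemma S3.** *Let $C_1\ge1$ and $B=\lceil20C_1/\alpha\rceil$. Let $g(x)$ be a tensor of order $j\le2$ that is the mean output of an efficient procedure whose output has norm at most $d^{C_1}$. Let $\psi=\sum_\ell\psi_\ell(y)h_\ell(s)$ satisfy $\sum_\ell(1+\ell^2)E\psi_\ell^2\le d^{2C_1}$. Put*
$$T_\ell=E_Q\{\psi_\ell(y)\,g(x)\otimes H_\ell(z)\},\qquad A=|E_Q\{\psi\,\langle g,v^{\otimes j}\rangle\}|.$$
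*If $A\ge2d^{-C_1}$, then one of the following holds.*

*(i) Some $\ell<B$ has $|\langle T_\ell,v^{\otimes(j+\ell)}\rangle|\ge A/(2B)$.*

*(ii) An efficient procedure, using only $g$ and draws from $Q$, returns with noticeable probability a tensor of order $j+B$ and alignment at least $d^{-\alpha/2}$.*

*Proof.* Let $\hat g_\ell(y)=E_z\{\langle g,v^{\otimes j}\rangle h_\ell(s)\}$. Then
$$A=\Big|\sum_\ell E\psi_\ell\hat g_\ell\Big|,\qquad E\psi_\ell\hat g_\ell=\langle T_\ell,v^{\otimes(j+\ell)}\rangle .$$
If (i) fails, the terms with $\ell\ge B$ sum to at least $d^{-C_1}$ in absolute value. Cauchy–Schwarz gives $\sum_{\ell\ge B}\ell^{-2}E\hat g_\ell^2\ge d^{-4C_1}$. Since $\sum_\ell E\hat g_\ell^2\le d^{2C_1}$, indices above $2d^{3C_1}$ contribute at most $d^{-4C_1}/4$. Hence some $\ell\in[B,2d^{3C_1}]$ has $E\hat g_\ell^2\ge d^{-4C_1}/3$.

Guess this $\ell$ and put $r^2=1-B/\ell$. Draw $(z,y)\sim Q$ and set
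$$S=E_\xi\{g(rz+\sqrt{1-r^2}\,\xi,\ y)\otimes H_B(\xi)\},\qquad \xi\sim N(0,I_d).$$
Bessel's inequality gives $\|S\|\le d^{C_1}$. By the addition formula for Hermite polynomials,
$$E_z\{\langle S,v^{\otimes(j+B)}\rangle h_{\ell-B}(s)\}=\left\{\binom\ell B r^{2(\ell-B)}(1-r^2)^B\right\}^{1/2}\hat g_\ell(y).$$
The expression in braces is a binomial probability at its mode, so it is at least $1/(\ell+1)$. Thus $E\langle S,v^{\otimes(j+B)}\rangle^2\ge d^{-7C_1}/9$.

With noticeable probability, therefore, $\langle S,v^{\otimes(j+B)}\rangle^2\ge d^{-7C_1}/18$. On this event $S$ is computable, and its Monte Carlo estimate has alignment at least $d^{-10C_1/(j+B)}\ge d^{-\alpha/2}$. ∎

**Choice of $B$.** In every use of Lemma S3 below:

- the estimate of $g$ has norm at most $4\sqrt d$;
- the series $\psi$ is controlled by (A2);
- $A\ge1/(4Nd)$.

We fix one $C_1$ that covers these bounds. Thus $B$ does not depend on the number of rounds, or on the running time or success probability of any intermediate finder. Each $\psi_\ell$ will be a constant multiple of some $\zeta_k$, so the tensor in (i) is computable by (A3).

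### S2. Proof of Proposition 1

We allow $\mu$ to shrink by a constant factor at each step.

**Step 1: reduction to a harmonic tensor.** Symmetrizing $T$ does not lower its alignment. Identify a symmetric tensor of order $b$ with the polynomial $p(x)=\langle T,x^{\otimes b}\rangle$. Use the Fischer inner product, for which $\|p\|^2=b!\|T\|^2$ and $\partial_i$ is adjoint to multiplication by $x_i$.

There is an orthogonal decomposition $p=\sum_i|x|^{2i}p_i$, with $p_i$ harmonic of degree $b-2i$ (Axler et al., 2001). For homogeneous $r$, the identity
$$\Delta(|x|^2r)=(2d+4\deg r)\,r+|x|^2\Delta r$$
gives $\||x|^2r\|^2\ge2d\|r\|^2$. Hence the tensor $T_i$ of $p_i$ satisfies $\|T_i\|^2\le Cd^{-i}\|T\|^2$. If $\operatorname{AL}(T)\ge\mu$, then $p(v)=\sum_ip_i(v)$ shows that some $i$ has
$$\frac{\langle T_i,v^{\otimes(b-2i)}\rangle^2}{\|T_i\|^2}\ge c\mu^bd^i=c\mu^{b-2i}(\mu^2d)^i .$$
Since $\mu^2d\to\infty$, we cannot have $b=2i$, and $\operatorname{AL}(T_i)\ge c\mu$.

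After guessing the order and $i$, we may assume that $T$ is harmonic, has norm one, and has a fixed order $b\ge1$. We condition each run on the event $\operatorname{AL}(T)\ge\mu$. The conditional law remains $\mathcal O_v$-invariant. Only a bounded number of independent runs will be used, and they all succeed with noticeable probability.

**Step 2: reduction to a matrix.** Let $T_{(q)}$ be the $d^q\times d^{b-q}$ unfolding of $T$. Define
$$A_q=E\,T_{(q)}T_{(q)}^\top,\qquad \pi_q=\|A_q\|^2 .$$
Each $A_q$ is positive semidefinite with trace one. Also $\pi_0=1$ and $\pi_b\ge\langle v^{\otimes b},A_bv^{\otimes b}\rangle^2\ge\mu^{2b}$. So there is a largest $q\in\{1,\dots,b\}$ with $\pi_q\ge\mu^2\pi_{q-1}$. Its maximality gives $\pi_q\ge\mu^{2q}$. Guess this $q$.

The range of $A_q$ lies in the space $\mathcal H_q$ of harmonic tensors of order $q$. Under $\mathcal O_v$, this space is the orthogonal sum of pairwise inequivalent irreducible spaces $\mathcal H_{q,j}$, $0\le j\le q$. Here $\mathcal H_{q,j}$ is isomorphic to the harmonic polynomials of degree $j$ in $d-1$ variables (Vilenkin, 1968). Let $D_j$ be its dimension. Since $A_q$ is symmetric and commutes with $\mathcal O_v$, it acts on $\mathcal H_{q,j}$ as a scalar $a_j$.

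Let $V$ insert $v$ into one slot of a tensor of order $q$. The compression of $V^\top V$ to $\mathcal H_q$ likewise acts on $\mathcal H_{q,j}$ as a scalar $k_j$. We claim that
$$k_j=\frac{(q-j)(q+j+d-3)}{q(d+2q-4)},\qquad\text{so that } k_j\ge1/q\text{ for }j<q. \tag{S3}$$
Take $v=e_1$ and $p\in\mathcal H_{q,j}$. The spherical Laplacians in $d$ and $d-1$ variables give
$$\sum_i\|(x_1\partial_i-x_i\partial_1)p\|^2=\{q(q+d-2)-j(j+d-3)\}\|p\|^2 .$$
On the other hand,
$$\sum_i\|x_1\partial_ip\|^2=q\|p\|^2+(q-1)\|\partial_1p\|^2,\qquad \sum_i\|x_i\partial_1p\|^2=(d+q-1)\|\partial_1p\|^2,$$
and $\sum_i\langle x_1\partial_ip,x_i\partial_1p\rangle=\|\partial_1p\|^2$ because $\Delta p=0$. Since $\|\partial_1p\|^2=qk_j\|p\|^2$, (S3) follows.

As $a_qD_q\le1$, we have $a_q^2D_q\le1/D_q\le Cd^{-q}=o(\mu^{2q})$. Therefore
$$\|VA_qV^\top\|^2=\sum_ja_j^2k_j^2D_j\ge q^{-2}(\pi_q-1/D_q)\ge c\mu^2\pi_{q-1}.$$

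Take an independent copy $T'$ and form $X=T_{(q-1)}^\top T'_{(q-1)}$. Obtain a $d\times d$ matrix $G$ by leaving one index open on each side of $X$ and choosing the other indices uniformly at random. Then
$$E\|G\|^2=d^{-2(b-q)}\pi_{q-1},\qquad E(v^\top Gv)^2=d^{-2(b-q)}\|VA_qV^\top\|^2 .$$
By Lemma S1, $\operatorname{AL}(G)\ge c\mu$ with noticeable probability.

**Step 3: reduction to a vector.** Symmetrize, normalize and condition as before. We may assume that $G$ is symmetric, $\|G\|=1$, $(v^\top Gv)^2\ge\mu^2$, and the law of $G$ is $\mathcal O_v$-invariant. Put $a=E\|Gv\|^2$, and guess which of the following cases holds.

If $a\ge\mu$, a uniformly chosen column $u$ of $G$ has $E\langle u,v\rangle^2=a/d$ and $E\|u\|^2=1/d$. Lemma S1 finishes the proof.

If $a<\mu$, let $u_0$ be uniform on the sphere and put $u_t=G_tu_{t-1}$, using independent copies $G_t$. Write $X_t=E\langle u_t,v\rangle^2$ and $Y_t=E\|u_t\|^2$. By invariance, both $E\,Gvv^\top G$ and $E\,G^2$ are nonnegative combinations of $vv^\top$ and $I-vv^\top$. Hence
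$$X_t\ge\mu^2X_{t-1},\qquad Y_t\le aX_{t-1}+\frac{Y_{t-1}}{d-1},$$
and so
$$\frac{Y_t}{X_t}\le\frac1\mu+\frac1{\mu^2(d-1)}\,\frac{Y_{t-1}}{X_{t-1}} .$$
We have $Y_0/X_0=d$ and $\mu^2(d-1)\ge d^\delta$. At $t=\lceil1/\delta\rceil+1$, it follows that $Y_t/X_t\le3/\mu$, while $X_t\ge\mu^{2t}/d$ is noticeable. Lemma S1 again finishes the proof. ∎

### S3. Proof of Proposition 2

Let $g(x_1,\dots,x_n)$ be the finder's conditional success probability, and let $p=Eg$. This function is used only in the analysis. Put $K=\lceil d^\kappa\rceil$ and $m_j=\sum_{|S|=j}Eg_S^2$, using the Hoeffding decomposition under $P_v^n$.

Choose $j$ to maximize $m_jK^{-j/2}$. Since $m_0=p^2$ and $m_j\le1$, this $j$ is bounded by a constant. Moreover,
$$m_{j+i}\le K^{i/2}m_j,\qquad \sigma^2:=m_j\Big/\binom nj\ge p^2n^{-j}.$$

Draw $n-j$ groups of $K$ observations. Let $U(x_1,\dots,x_j)$ be the average of $g$ when its remaining arguments range over all choices of one observation from each group. Let $U^*$ be the top Hoeffding component of $U$ in $(x_1,\dots,x_j)$. Averaging over the groups,
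$$E\|U^*-g_{\{1,\dots,j\}}\|_{L^2(P_v^j)}^2=\sum_{i\ge1}\binom{j+i}{i}K^{-i}\frac{m_{j+i}}{\binom nj}\le\sigma^2\{(1-K^{-1/2})^{-j-1}-1\}=o(\sigma^2).$$
Thus $E_{P_v^j}U^2\ge\sigma^2/4$ with probability $1-o(1)$. Since $0\le U\le1$, Cauchy–Schwarz gives
$$E_{P_v^j}U^2\le(E_{Q^j}U)^{1/2}(E_QL^2)^{j/2}.$$
By (A2), $E_{Q^j}U$ is then noticeable.

Now run the finder on $j$ simulated null observations and one random member of each group. Repeat this polynomially many times, for each possible $j$, reusing the same groups. The resulting list of unit vectors contains one of alignment at least $\mu$ with probability $1-o(1)$.

Construct a second list from independent data. Each of its entries has an $\mathcal O_v$-invariant law. Concentration on the sphere and a union bound give, with probability $1-o(1)$,
$$|\langle u,u'\rangle-\langle u,v\rangle\langle u',v\rangle|\le d^{-1/2}\log d=o(\mu)$$
for every $u$ in the first list and $u'$ in the second.

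Return the $u$ from a pair that maximizes $|\langle u,u'\rangle|$. Let $r,r'\ge\sqrt\mu$ be the largest absolute correlations with $v$ in the two lists. Then $|\langle u,v\rangle|\,r'\ge rr'-o(\mu)$, so $\langle u,v\rangle^2\ge(1-o(1))\mu$. At most $2nK\le4nd^\kappa$ observations were used. ∎

### S4. Proofs of Propositions 3–5

In this section, the finder guesses which case, degree and alternative applies.

**Proof of Proposition 3.** Let $F$ be the acceptance probability of the test as a function of its input. Draw $t$ uniformly from $[0,1]$ and put $P_t=tP_v+(1-t)Q$. We can simulate $P_t$ from $P_v$. Construct $\varphi=\varphi_D$ by Lemma S2 with $P=P_t$, and set
$$A=E_Q\{(L-1)\varphi\},\qquad W=\|\varphi\|_{L^2(Q)} .$$
Since $\frac{d}{dt}E_{P_t^n}F=nE_DA$, we have $EA\ge\varepsilon/n$. Also $|A|\le4$. Since $Q\le P_t/(1-t)$,
$$EW\le\int_0^1\left\{\frac{2}{n(1-t)}\right\}^{1/2}dt=2\sqrt{2/n}.$$
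By Lemma S1, with noticeable probability, $A\ge1/(4N)$ and $A\ge W/(6\sqrt N)$.

On this event, apply Lemma S3 with $g=\varphi$ and $\psi=L-1$. Alternative (ii) suffices, because $d^{-\alpha/2}\ge\mu d^{2\delta}$. Under alternative (i), we have $\ell\ge1$, and (S1) and (2) give
$$\operatorname{AL}(T_\ell)^\ell\ge\frac{c}{N\lambda_\ell^2}\ge c\mu^{\ell-2}d^{\alpha-1}=c\mu^\ell d^\alpha .$$
This also suffices, including the Monte Carlo loss. ∎

**Proof of Proposition 4.** Let $F=E(uu^\top\mid x_1,\dots,x_m)$ and $a=E\langle u,v\rangle^2$. By equivariance, for every unit vector $w$,
$$E_{P_w^m}F=a\,ww^\top+\frac{1-a}{d-1}(I-ww^\top).$$
Let $e$ be a unit vector orthogonal to $v$, and put $w(\theta)=v\cos\theta+e\sin\theta$. The derivative of $v^\top(E_{P_{w(\theta)}^m}F)e$ at $\theta=0$ is $(da-1)/(d-1)$.

We compute this derivative a second way. The likelihood ratio of $P_w$ is $\sum_\ell\zeta_\ell(y)\langle H_\ell(z),w^{\otimes\ell}\rangle$. The first two derivatives of $w(\theta)^{\otimes\ell}$ have norm $O(\ell)$. So (A2) makes the likelihood ratio differentiable in $L^2(Q)$, with derivative $L'(s,y)\langle z,e\rangle$ at $\theta=0$, where
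$$L'=\sum_{\ell\ge1}\sqrt\ell\,\zeta_\ell(y)h_{\ell-1}(s).$$
Construct $\varphi=\varphi_D$ by Lemma S2 with $P=P_v$. Apply the product rule and sum over an orthonormal basis of $v^\perp$. Since $E_Q\{L'(z-sv)\}=0$, the centering in $\varphi$ has no effect, and we obtain
$$da-1=m\,E_DA,\qquad A=E_Q\{L'(s,y)\,v^\top\varphi(x)(z-sv)\}. \tag{S4}$$

Put $W=\|\varphi\|_{L^2(P_v)}$. We have $EA\ge a_0:=d\mu/(5m)$, $EW\le b_0:=\sqrt{2/m}$, and $|A|\le d^{O(1)}$. Define $R=2b_0A/a_0$. By Lemma S1, with noticeable probability,
$$R\ge W+b_0/2,\qquad A=\frac{R\,d\mu}{10\sqrt{2m}}\ge\frac{a_0}4. \tag{S5}$$
Fix such a $D$. We consider two cases, according to the size of $\varphi$ under the null law.

*Case 1: $\|\varphi\|_{L^2(Q)}\le2R$.* The matrix $\varphi(x)$ is symmetric, so
$$A=E_Q\{L'\langle\varphi z,v\rangle\}-E_Q\{sL'\langle\varphi,v^{\otimes2}\rangle\}.$$
The Hermite recurrence gives
$$sL'=\sum_{\ell\ge1}\ell\,\zeta_\ell h_\ell+\sum_{\ell\ge2}\sqrt{\ell(\ell-1)}\,\zeta_\ell h_{\ell-2}.$$
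Replacing $\varphi z$ by $\varphi z\,1\{\|z\|^2\le2d\}$ changes $A$ by an exponentially small amount. Up to that error, $A$ is a sum of three expressions of the form in Lemma S3. In each, $\|g\|_{L^2(Q)}\le CR\sqrt d$, and one of the three has absolute value at least $A/4$.

Apply the lemma to that expression. Alternative (ii) suffices, since $\mu\le d^{-\alpha}$. Alternative (i) gives a tensor $T$ whose weight is a multiple of $\zeta_\ell$, for some $1\le\ell\le B+1$. Its order $b$ is $\ell$ or $\ell+2$, and $b\le B+2$. By (S1), $\|T\|\le C\lambda_\ell R\sqrt d$. Using (S5), (2) and $m\le Nd^{\alpha/4}$,
$$\operatorname{AL}(T)^b\ge\frac{cA^2}{\lambda_\ell^2R^2d}\ge\frac{c\,d\mu^2}{m\lambda_\ell^2}\ge c\mu^\ell d^{3\alpha/4}\ge c\mu^bd^{3\alpha/4}.$$
Its Monte Carlo estimate therefore has alignment at least $\mu d^{\alpha/(2b)}\ge\mu d^{2\delta}$.

*Case 2: $\|\varphi\|_{L^2(Q)}>2R$.* Put $g(x)=\|\varphi(x)\|^2\in[0,4]$ and $\bar g=E_Qg$. The inner product of two independent estimates of $\varphi(x)$ is a bounded unbiased estimate of $g(x)$. By (S5), $\bar g\ge2/m$ and $E_{P_v}g=W^2\le\bar g/4$. Hence
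$$|E_Q\{(L-1)g\}|\ge3\bar g/4 .$$
Apply Lemma S3 with $\psi=L-1$. Again (ii) suffices. Under (i), Hölder's inequality and (S2) give, for every fixed $q>1$,
$$\|T_\ell\|\le C_q\|g\|_{L^q(Q)}\le C_q'\,\bar g\,m^{1-1/q}.$$
For $q$ close enough to one, this is at most $\bar g\,d^{\alpha/8}$. Thus $\operatorname{AL}(T_\ell)\ge cd^{-\alpha/4}$, which suffices as well. ∎

**Proof of Proposition 5.** Let $\ell\ge2$ violate (2). Then $\lambda_\ell$ is noticeable. From $N'$ fresh observations form
$$Y=\frac1{N'\lambda_\ell^2}\sum_i\zeta_\ell(y_i)H_\ell(z_i)=v^{\otimes\ell}+\Xi,\qquad E\,\Xi=0 .$$
Only the direction of $Y$ is used, so $\lambda_\ell$ need not be known. For every fixed $p>1$ and unit tensor $M$, Hölder's inequality and (S2) give
$$E\zeta_\ell^2\langle H_\ell,M\rangle^2\le(E\zeta_\ell^2)^{1-1/p}\big(E\zeta_\ell^2|\langle H_\ell,M\rangle|^{2p}\big)^{1/p}\le C_p\lambda_\ell^{2-2/p}.$$
Consequently,
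$$E\langle\Xi,M\rangle^2\le\sigma^2:=\frac{d^{o(1)}}{N'\lambda_\ell^2}\le\mu^{\ell-2}d^{-1-\alpha/2}. \tag{S6}$$

Let $u$ be a unit vector, independent of $Y$, with $\langle u,v\rangle^2\ge\mu$. Contracting $Y$ with $u^{\otimes(\ell-1)}$ gives $\langle u,v\rangle^{\ell-1}v$ plus an error. The error has mean square at most $d\sigma^2$, and its component along $v$ has mean square at most $\sigma^2=o(\mu^{\ell-1})$. With probability at least $1/2$, the result has alignment at least
$$c\min\{1,\mu^{\ell-1}/(d\sigma^2)\}\ge c\mu d^{\alpha/2}\ge\mu d^\delta .$$

If $\mu=d^{-1/2}$, then $\sigma^2\le d^{-(\ell+\alpha)/2}$. With probability at least $1/2$, we have $\langle Y,v^{\otimes\ell}\rangle\ge1/2$ and $\|Y\|^2\le Cd^{(\ell-\alpha)/2}$. Hence $\operatorname{AL}(Y)\ge c\mu d^{\alpha/(2\ell)}\ge\mu d^{2\delta}$. ∎

### S5. Proofs of Theorem 1 and Corollary 1

**Proof of Theorem 1.** The index $J$ is bounded by a constant. Use $\kappa=\alpha/(8J)$ in Proposition 2. The first level that is not subcritical, and a degree violating (2), have boundedly many possible values and can be guessed.

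Each subcritical round multiplies the sample size by at most $Cd^\kappa$. Throughout these rounds the sample size is thus at most $C^JNd^{\alpha/8}\le Nd^{\alpha/4}$, as Proposition 4 requires. Each remaining round adds at most $CNd^{2\alpha}$ observations. Every round reaches the next level, since $c\mu_id^{2\delta}\ge\mu_{i+1}$. There are boundedly many rounds, each with polynomial overhead, so the last finder is efficient.

Step 3 of Algorithm 1 therefore starts from an algorithm on $CNd^{2\alpha+\kappa}$ observations whose unit output satisfies $a=E\langle u,v\rangle^2\ge d^{-\alpha}/4$. By equivariance, $E\,uu^\top$ has leading eigenvector $v$ and eigenvalue gap
$$(da-1)/(d-1)\ge d^{-\alpha}/5 .$$
By Chebyshev's inequality, the average in Step 4 is within $d^{-5\alpha/2}\log d$ of its mean with probability $1-o(1)$. The error in a leading eigenvector, up to sign, is at most a constant times the perturbation divided by the gap (Davis and Kahan, 1970). It is therefore at most $d^{-\alpha}$. The total sample size is at most $CNd^{7\alpha+\kappa}\le Nd^\eta$. ∎

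**Proof of Corollary 1.** Run a consistent equivariant estimator on two independent samples, and accept if the outputs have absolute inner product above $1/2$. Under $Q$ the outputs are independent and uniform on the sphere. Hence $\theta_{\rm det}\le\theta_{\rm rec}$.

If $\theta_1<\infty$, form two independent copies $Y,Y'$ of the statistic in Proposition 5, with $\ell=1$ and $\lceil d^{1/2+\theta_1+\eta}\rceil$ observations each. The factor $\lambda_1^2$ can be estimated by simulation. The variance calculation in (S6) gives $\sigma^2=o(d^{-1/2})$ under both laws. The statistic $\langle Y,Y'\rangle$ has mean $1$ under $P_v$, mean $0$ under $Q$, and variance at most $2\sigma^2+d\sigma^4=o(1)$. Thus $\theta_{\rm det}\le1/2+\theta_1$.

Conversely, if $\theta_{\rm det}<\theta<1/2+\theta_1$, Theorem 1 applies with $\varepsilon=1/2$, $n\le d^\theta$ and every small $\eta$. This gives $\theta_{\rm rec}\le\theta$. ∎

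### S6. Proof of Theorem 2

**Step 1: the conditions hold.** Put $r_*=\min(\gamma,\log d)$. For $r\in[r_*,\gamma]$, consider the link $s\sim N(0,1)$, $y=rs+\beta e\pmod1$. Its conditional density is
$$p(y\mid s)=\sum_{k\in\mathbb Z}\exp\{-2\pi^2\beta^2k^2+2\pi ik(y-rs)\}.$$
Gaussian integration by parts gives
$$E_s\{h_\ell(s)p(y\mid s)\}=(\ell!)^{-1/2}\sum_k(-2\pi ikr)^\ell e^{-2\pi^2k^2(r^2+\beta^2)}e^{2\pi iky}.$$
Since $r^2/\log d\to\infty$, the marginal density of $y$ differs from one by a negligible amount. Also, $\lambda_\ell$ is negligible for each fixed $\ell\ge1$. Thus $Q$ is negligibly close to the CLWE null law, and (1) holds for every polynomial $N$.

Condition (A1) is immediate. The first four $s$-derivatives of $p(y\mid s)$ are polynomially bounded, which gives (A2). Labels can be sampled. The functions $\zeta_\ell$ need not be evaluated, since every level is subcritical and (S1) excludes alternative (i) of Lemma S3.

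**Step 2: a test for shorter secrets.** Run the given test on $\lceil\varepsilon^{-2}\log^2d\rceil$ independent batches. Compare its acceptance frequency with the null frequency, estimated by simulation. By Hoeffding's inequality, this gives a test on at most $2N\log^2d$ observations with negligible errors for every secret of norm $\gamma$.

Replacing $y$ by $y+\tau z_1\pmod 1$ changes the secret from $w$ to $w+\tau e_1$ and preserves the CLWE null law. If $\|w\|\le r$, some $\tau\in[0,2r]$ makes $\|w+\tau e_1\|=r$. By Pinsker's inequality, changing the secret by a vector $\Delta$ changes the law of $M$ observations by at most $\sqrt M\|\Delta\|/\beta$ in total variation. For $M\le Nd$, we can therefore restrict $\tau$ to a grid of mesh $\beta/(Nd)$, at a cost of $o(1)$ in total variation.

Accept if the amplified test accepts for some grid value $\tau\in[0,2\gamma]$. The grid has polynomial size, so the null acceptance probability remains negligible. The power is $1-o(1)$ for every $\|w\|\le\gamma$.

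Theorem 1, with $\eta/2$ in place of $\eta$, now applies at each radius $r\in[r_*,\gamma]$. It estimates the direction of the secret, up to sign, with error $d^{-\eta/16}$ from $O(Nd^{\eta/2}\log^2d)$ observations.

**Step 3: refinement.** Put $r_i=\max(r_*,\gamma d^{-i\eta/20})$ and $\hat w_0=0$. Suppose $\|w-\hat w_i\|\le r_i$. On fresh data, replace $y$ by $y-\langle z,\hat w_i\rangle+\tau z_1\pmod 1$. For some grid value of $\tau$, the new secret is within $\beta/(Nd)$ of a vector of norm $r_i$.

Apply Step 2 at radius $r_i$ to obtain $\hat v$. With probability $1-o(1)$, one choice of sign in
$$\hat w_{i+1}=\hat w_i-\tau e_1\pm r_i\hat v$$
has error at most $r_id^{-\eta/16}+1/d\le r_{i+1}$. After a bounded number of stages $r_i=r_*$, and one more stage gives error at most $d^{-\eta/20}$. Trying all grid values and signs at every stage yields a list of polynomial size. It contains a vector with this error with probability $1-o(1)$.

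**Step 4: selection.** For any candidate $\hat w$,
$$E\cos\{2\pi(y-\langle z,\hat w\rangle)\}=\exp\{-2\pi^2(\beta^2+\|w-\hat w\|^2)\}.$$
With $\lceil d^{\eta/2}\rceil$ fresh observations, Hoeffding's inequality shows that all these means are estimated to within $d^{-\eta/5}$ with probability $1-o(1)$. Since $\beta\le1$, the candidate with the largest estimate satisfies $\|w-\hat w\|^2\le Cd^{-\eta/10}$. Its error is thus at most $d^{-\eta/25}$. The total sample size is $O(Nd^{\eta/2}\log^2d)\le Nd^\eta$. ∎
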